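\documentclass[10pt]{article}
\usepackage{latexsym,amsmath,amssymb,theorem}
\usepackage[margin=1.15in]{geometry}
\theorembodyfont{\upshape}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\G{{\cal G}}
\def\H{{\cal H}}
\def\F{{\cal F}}
\def\E{{\cal E}}
\def\A{{\cal A}}
\def\C{{\cal C}}
\def\cZ{{\cal Z}}
\def\one{{\bf 1}}
\def\ssum{\sideset{}{^*}\sum}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\pfof}[1]{\noindent{\bf Proof} (of #1): }
\newcommand{\eop}{\qquad$\Box$\medskip}

\begin{document}

\begin{center}
{\bf\Large On the Existence and Symmetry of the Diffusion Coefficient\\[1mm] of Asymmetric Lattice Gases in Every Dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{4mm}
\begin{center}\small
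\begin{minipage}{4.9in}
ABSTRACT: We prove the fluctuation-dissipation theorem in every dimension, for all elliptic finite range lattice gases that preserve the Bernoulli measures. In a suitable basis all entries of the Green--Kubo matrix, except at most one, converge with a rate. Time reversal transposes this matrix, and it is symmetric for a class of gases that contains every simple exclusion process.
\end{minipage}
\end{center}

\section{Introduction}

The currents of a non-gradient particle system are studied through the fluctuation-dissipation theorem. It asserts that, in a suitable Hilbert space, they differ from density gradients by terms in the closed range of the generator:
\begin{equation}
w_i-\sum_{k=1}^d D_{ik}\,(\xi(0)-\xi(e_k))\in\overline{L\G_\rho}.
\label{fd}
\end{equation}
For asymmetric simple exclusion this is known when the jumps have mean zero \cite{X} and when $d\ge3$ \cite{EMY,LY}. The mean zero case was also treated with speed change \cite{K}. Loulakis \cite{Lo} showed that the diffusion coefficient $D$ of simple exclusion is symmetric, which settled a question of Landim, Olla and Yau \cite{LOY}. His argument starts from (\ref{fd}), so it applies only where (\ref{fd}) is available. With speed change $D$ need not be symmetric, by an example of De Carlo, Gabrielli and Gon\c calves \cite{DGG}.

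In $d\le2$ simple exclusion is superdiffusive along its drift \cite{LQSY,Y}. Quastel and Valk\'o \cite{QV} considered general speed change gases with Bernoulli invariant measures, for which the derivatives of the flux predict whether the diffusivity has a finite limit or diverges. They proved divergence where it is predicted, and boundedness in the other cases. Recently Moulard \cite{M} found the sharp asymptotics of the diffusivity of planar simple exclusion when the antisymmetric part of the jump law is supported on a line. The transverse current is then a gradient. This fails already for the totally asymmetric process that jumps north and east.

Here we prove the fluctuation-dissipation theorem for the whole class of \cite{QV}, with no condition on the dimension, the flux or the density $\rho\in(0,1)$. We show that the diffusivity converges in all the cases where a limit was predicted, and we extend the theorem of Loulakis to this setting. In particular every planar simple exclusion process with a drift has a transverse diffusion coefficient.

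The main step is a Liouville theorem for $L$. That such a statement can replace a sector condition is the idea of \cite{HTV}. The usual verification truncates functions in their degree. We truncate instead in the diameter of the sets that index the Walsh expansion, as in Varadhan's analysis of closed forms \cite{V1}. Only the extreme points of a set feel this truncation, and so the estimates are uniform in the degree. This suffices for $d\ge2$. For $d=1$ we pass to a special gas with the same flux, whose generator is dissipative for the $L^1$ norm of the gradient. The rates come from Widman's hole-filling argument \cite{W}; for Caccioppoli inequalities and rates in reversible particle systems see \cite{GGM,FGW}.

\section{Notation and Results}

For $\xi\in\{0,1\}^{\Z^d}$ let $\tau_x\xi=\xi(x+\cdot)$, and let $\xi^{xy}$ be $\xi$ with the values at $x$ and $y$ exchanged. Put $\tau_xf(\xi)=f(\tau_x\xi)$ and $\nabla_{xy}f(\xi)=f(\xi^{xy})-f(\xi)$. We consider generators
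\[
L=\sum_{x,y}c_{xy}\nabla_{xy},\qquad c_{x,x+z}(\xi)=r_z(\tau_x\xi)\,\xi(x)(1-\xi(x+z)).
\]
The $r_z\ge0$, $z\ne0$, are local functions, all but finitely many vanish, and $r_z$ does not depend on $\xi(0),\xi(z)$. As in \cite{QV} we assume:
\begin{itemize}
\item[(A1)] Every Bernoulli product measure $\mu_\theta$ is invariant.
\item[(A2)] The vectors $z$ for which $r_z+\tau_zr_{-z}$ is strictly positive generate $\Z^d$.
\end{itemize}
Simple exclusion is the case of constant $r_z$. The adjoint $L^*$ has rates $c^*_{yx}(\xi)=c_{xy}(\xi^{xy})$ and satisfies the same assumptions. Objects attached to it carry a star. We fix $\rho\in(0,1)$, write $\av{\cdot}_\theta$ for the expectation under $\mu_\theta$, and set $\av\cdot=\av\cdot_\rho$ and $\chi=\rho(1-\rho)$. Constants $c,C>0$ may depend on the rates, on $\rho$ and on the fixed vectors or local functions in a statement.

The current, the flux and the normalized current are
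\[
W=\frac12\sum_z z\,(c_{0z}-c_{z0}),\qquad j(\theta)=\av W_\theta,\qquad w=W-j(\rho)-j'(\rho)(\xi(0)-\rho).
\]
The flux is a polynomial that vanishes at $0$ and $1$, and $j^*=-j$. For $\alpha\in\R^d$ we write $w_\alpha=\alpha\cdot w$ and $\nabla_\alpha\xi=\sum_k\alpha_k(\xi(0)-\xi(e_k))$.

Let $\G_\rho$ consist of the local $g$ such that $\av g_\theta$ and $\partial_\theta\av g_\theta$ vanish at $\theta=\rho$. It contains $w_\alpha$, $\nabla_\alpha\xi$ and $Lf$ for every local $f$. For $f,g\in\G_\rho$ and $\beta\in\R^d$ put
\[
\av{g,f}_0=\sum_x\av{g\,\tau_xf},\qquad t(g)=\sum_x x\av{g\,\xi(x)},
\]
\[
\E(\beta,f)=\frac12\sum_z\Big\langle c_{0z}\Big(\sum_x\nabla_{0z}\big[(\beta\cdot x)\xi(x)+\tau_xf\big]\Big)^2\Big\rangle,
\]
\begin{equation}
\av{\av g}=\sup_{\beta\in\R^d,\ f\in\G_\rho}\big\{2\beta\cdot t(g)+2\av{g,f}_0-\E(\beta,f)\big\}.
\label{norm}
\end{equation}
The space of fluctuations $\H(\rho)$ is the Hilbert space obtained from $\{g\in\G_\rho:\av{\av g}<\infty\}$ by identifying null vectors with $0$ and completing. For simple exclusion (\ref{norm}) is the squared norm used in \cite{Lo}.

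Finite speed of propagation \cite[Theorem I.3.9]{Li} has the following standard consequence. The process induces a strongly continuous contraction semigroup $P_t$ on the completion of $\G_\rho$ under $\av{\cdot,\cdot}_0$. Its generator is the closure of $L$ on $\G_\rho$, and its adjoint is the semigroup of the reversed process. The Green--Kubo matrix $D_\lambda$, $\lambda>0$, is defined by
\begin{equation}
\chi\;\alpha\cdot D_\lambda\beta=\sigma(\alpha,\beta)-\av{w^*_\beta,(\lambda-L)^{-1}w_\alpha}_0,\qquad \sigma(\alpha,\beta)=-\beta\cdot t(w_\alpha).
\label{gk}
\end{equation}

Call an integer $n\ge2$ {\em low} if $d(n-1)\le2$. The low integers are $2,3$ for $d=1$ and $2$ for $d=2$, and there are none for $d\ge3$. The space of {\em diffusive directions} is
\[
E=\{\alpha\in\R^d:\ \alpha\cdot j^{(n)}(\rho)=0\text{ for every low }n\}.
\]
It has codimension at most one. For simple exclusion with nonzero drift in $d\le2$ it is the orthogonal complement of the drift. We also set
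\[
\nu=d(n_0-1),\qquad n_0=\inf\{n\ge2:j^{(n)}(\rho)\ne0\}\in\{2,3,\ldots,\infty\}.
\]
Then $E=\R^d$ exactly when $\nu\ge3$, and $\nu=1$ occurs only for $d=1$.

\begin{theorem}\label{t1}
In every dimension, $\H(\rho)$ is the direct sum of $\{\nabla_\beta\xi:\beta\in E\}$ and $\overline{L\G_\rho}$. If $\beta\perp E$ then $\nabla_\beta\xi\in\overline{L\G_\rho}$. The current $w_\alpha$ has finite norm if and only if $\alpha\in E$.
\end{theorem}

There is therefore a unique matrix $D$, vanishing on $E^\perp$ and with range in $E$, such that
\begin{equation}
w_\alpha-\sum_{i,k}\alpha_iD_{ik}(\xi(0)-\xi(e_k))\in\overline{L\G_\rho}\qquad\text{for all }\alpha\in E.
\label{D}
\end{equation}
When $E=\R^d$ this is (\ref{fd}). Let $\delta(\lambda)$ stand for $\lambda^c$ if $\nu\ge3$, and for $\exp(-c\sqrt{\log(1/\lambda)})$ if $\nu=2$.

\begin{theorem}\label{t2}
Suppose that $\nu\ge2$ and that at least one of $\alpha,\beta$ lies in $E$. Then $\alpha\cdot D_\lambda\beta$ has a finite limit as $\lambda\downarrow0$, with error $O(\delta(\lambda))$. If both lie in $E$ the limit is $\alpha\cdot D\beta$. For any $\nu$ and $\alpha\notin E$ we have $\alpha\cdot D_\lambda\alpha\to\infty$. In particular $D_\lambda-D_\lambda^T$ always converges.
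\end{theorem}

\begin{theorem}\label{t3}
For every gas, $D^*_\lambda=D_\lambda^T$ and $D^*=D^T$. Suppose that the gas is reversible, or that each $r_z$ is invariant under the reflection $x\mapsto z-x$. Then $D_\lambda$ and $D$ are symmetric. This applies to all simple exclusion processes satisfying (A2), in every dimension.
\end{theorem}

The divergence in Theorem \ref{t2} is due to \cite{LQSY,QV}, who also give rates; our proof recovers it in passing. The model of \cite{DGG} satisfies (A1) and (A2), so the hypothesis for symmetry in Theorem \ref{t3} cannot be omitted. We do not claim that $\delta(\lambda)$ is optimal.

\section{Some Properties of $\H(\rho)$}

A local function has an expansion $f=\sum_A\hat f(A)\Psi_A$ in the orthonormal basis $\Psi_A=\prod_{x\in A}\chi^{-1/2}(\xi(x)-\rho)$. Let $\F$ be the space of translation invariant real functions of finite sets $A\subset\Z^d$ that vanish when $|A|\le1$. Let $\F_c$ consist of those supported on finitely many translation classes. The symbol $\sum^*$ denotes summation modulo translations, and
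\[
(F,G)=\ssum_A F(A)G(A),\qquad \|F\|^2=(F,F).
\]
Setting $\bar f(A)=\sum_x\hat f(A+x)$ for $|A|\ge2$ maps $\G_\rho$ onto $\F_c$. If $\one_n$ is the indicator of $\{|A|=n\}$, then for $f,g\in\G_\rho$ and $n\ge2$
\begin{equation}
\av{g,f}_0=(\bar g,\bar f),\qquad (\bar g,\one_n)=\frac{\chi^{n/2}}{n!}\,\partial^n_\theta\av g_\theta\big|_{\theta=\rho}.
\label{dict}
\end{equation}
The matrix $L(A,B)=\av{\Psi_AL\Psi_B}$ has finitely many nonzero entries in each row and column. Differentiating $\av{L^*\Psi_A}_\theta=0$ gives $\sum_{|B|=n}L(A,B)=0$ for all $n$. Thus $LF(A)=\sum_BL(A,B)F(B)$, $|A|\ge2$, defines an operator on all of $\F$, and
\[
\overline{Lf}=L\bar f,\qquad L\one_n=L^*\one_n=0,\qquad (G,LF)=(L^*G,F)\quad\text{if $F$ or $G$ is in }\F_c .
\]

Call $\{A,B\}$ an {\em edge} if $B$ arises from $A$ by moving one point to a neighbouring site outside $A$, and let $\|F\|_1^2=\sum^*_{\rm edges}(F(A)-F(B))^2$. Any exchange is a product of nearest neighbour exchanges, and also of exchanges along the vectors in (A2). So $\E$ is comparable to the form of symmetric nearest neighbour exclusion. Since $\E(0,f)=-\av{f,Lf}_0$, we get
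\begin{equation}
\E(\beta,f)\asymp|\beta|^2+\|\bar f\|_1^2,\qquad -(F,LF)\asymp\|F\|_1^2\quad(F\in\F_c).
\label{coer}
\end{equation}

For $e\in\{\pm e_1,\ldots,\pm e_d\}$ let $M_e(A)=\max_{x\in A}e\cdot x$, with $M_e(\emptyset)=-\infty$. The {\em spread} $s(A)=\sum_eM_e(A)$ is the sum of the side lengths of the smallest box containing $A$. For $R\ge3$ put
\[
\tn F^2=\|F\|_1^2+R^{-2}\|F\|^2,\qquad \gamma_1(R)=R,\quad\gamma_2(R)=\log R,\quad\gamma_m(R)=1\ \ (3\le m\le\infty).
\]
Given $e$, call $e\cdot x$ the height of $x$, and order $\Z^d$ lexicographically with the height as first coordinate. Given also a constant $K'$, let $\C_k$ be the family of sets whose $k$ highest points have diameter at most $K'$. Let $\C$ be the family of sets whose two highest points differ in height by at most $K'$.

\begin{lemma}\label{hardy}
(i) For $F\in\F_c$ we have $\sum^*_{|A|\ \rm not\ low}s(A)^{-2}F(A)^2\le C\|F\|_1^2$.

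(ii) For $F\in\F$ and $k\ge2$, with $C$ depending also on $k$ and $K'$,
\[
\ssum_{A\in\C_k}F(A)^2\le C\gamma_{d(k-1)}(R)\tn F^2,\qquad \ssum_{A\in\C}F(A)^2\le CR\,\tn F^2 .
\]
\end{lemma}

\pf We use two classical inequalities on an orthant $\N^m$, where $\N=\{0,1,\ldots\}$. They follow by reflection from the Green function bound and Hardy's inequality on $\Z^m$:
\[
\varphi(0)^2\le C\gamma_m(R)\sum\big(|\nabla\varphi|^2+R^{-2}\varphi^2\big),\qquad
\sum\frac{\varphi(z)^2}{1+|z|^2}\le C\sum|\nabla\varphi|^2 .
\]
The second requires $m\ge3$ and finite support.

Fix $l\ge1$. A set with more than $l$ points is described by the set $A_0$ left after deleting its $l$ highest points, and by the last $l$ increments $z\in P^l$ of its ordered points. Here $P$ is the set of lexicographically positive vectors. Write $F(A)=\varphi_{A_0}(z)$. Adding a positive unit vector to one increment shifts at most $l$ points. Shifting them one at a time, the highest first, gives a path of at most $l$ edges along which $A_0$ does not change. Each edge lies on boundedly many such paths. Hence
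\[
\ssum_{A_0}\sum_{P^l}|\nabla\varphi_{A_0}|^2\le C_l\|F\|_1^2 .
\]

For (i) take $l=\lceil3/d\rceil$, so that $|A|>l$ exactly when $|A|\ge2$ is not low. The set $P^l$ is a finite union of orthants of dimension $dl\ge3$, and $1+|z|\le Cs(A)$. So Hardy's inequality applies to each $\varphi_{A_0}$.

For the first bound in (ii) take $l=k-1$. Only boundedly many $z$ occur in $\C_k$, and each is the corner of an orthant of dimension $d(k-1)$ contained in $P^l$. Apply the first inequality there. For the second bound take $l=1$ and apply it with $m=1$ on the half-lines $z+\N e$. \eop

Let $H_1$ be the completion of $\F_c$ under $\|\cdot\|_1$, let $H_{-1}$ be its dual, and let $\cZ$ be the span of the $\one_n$ with $n$ low. The edges connect all sets of a given cardinality. By this and Lemma \ref{hardy}(i), each element of $H_1$ is represented by a function in $\F$ that is unique modulo $\cZ$. The norm is still $\|\cdot\|_1$, and Lemma \ref{hardy}(i) remains true. An element of $H_{-1}$ is identified with a function in $\F$ by restricting it to $\F_c$.

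\begin{lemma}\label{space}
(i) A function $G\in\F_c$ lies in $H_{-1}$ if and only if it is orthogonal to $\cZ$. In particular $L\F_c\subset H_{-1}$, and $\bar w_\alpha\in H_{-1}$ if and only if $\alpha\in E$.

(ii) The map $g\mapsto(t(g),\bar g)$ extends to an isomorphism of $\H(\rho)$ onto $\R^d\times H_{-1}$.

(iii) The functional $g\mapsto\beta\cdot t(g)+(\bar g,U)$, with $\beta\in\R^d$ and $U\in H_1$, vanishes on $L\G_\rho$ if and only if $L^*U=-\bar w^*_\beta$.
\end{lemma}

\pf (i) If $G\perp\cZ$, its part in low cardinalities pairs with $F$ through finitely many differences along edges. The rest is controlled by Lemma \ref{hardy}(i). Conversely, for low $n$ the functions $(1-\log s/\log k)_+\one_n$ tend to $\one_n$ pointwise as $k\to\infty$, while their squared $H_1$ norms are $O(1/\log k)$. The two consequences follow from $L^*\one_n=0$ and (\ref{dict}).

(ii) By (\ref{coer}), $\av{\av g}\asymp|t(g)|^2+\|\bar g\|_{-1}^2$. The image of $\nabla_\beta\xi$ is $(-\chi\beta,0)$. The space $\F_c\cap H_{-1}$ separates the points of $H_1$, so it is dense in $H_{-1}$.

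(iii) For $f\in\G_\rho$ we have $\beta\cdot t(Lf)=\sum_{x,z}(\beta\cdot z)\av{f\,c^*_{x,x+z}}=(\bar f,\bar w^*_\beta)$. \eop

Let $\A_R=\{A:R/2\le s(A)\le4R\}$ and $R_i=16^i$. From now on $R$ and $i$ exceed a fixed constant. Define
\[
N_R(F)^2=\ssum_{{\rm edges\ in\ }\A_R}(F(A)-F(B))^2+R^{-2}\ssum_{A\in\A_R}F(A)^2 .
\]
Let $F^R$ be $F$ minus the element of $\cZ$ that has the same average as $F$ over $\{A\in\A_R:|A|=n\}$ for each low $n$. Put $\varepsilon_i(F)=N_{R_i}(F^{R_i})^2$.

\begin{lemma}\label{ann}
(i) For $F\in H_1$ we have $\sum_i\varepsilon_i(F)\le C\|F\|_1^2$.

(ii) Let $\psi$ be a fixed bounded Lipschitz function and $\psi_R(A)=\psi(s(A)/R)$. Then $\tn{\psi_RF}\le C\tn F$ and $N_R(\psi_RF)\le CN_R(F)$. If $\psi$ vanishes outside $[2/3,7/2]$, then $\tn{\psi_RF}\le CN_R(F)$.
\end{lemma}

\pf (i) The $\A_{R_i}$ are disjoint, so Lemma \ref{hardy}(i) handles the cardinalities that are not low. The classes of a low cardinality form a half-line, a quadrant, or $(\Z^2\setminus\{0\})/\pm$, and $s$ is the $\ell^1$ distance to the origin up to a constant shift. The part in $\A_R$ is an interval, a quarter annulus or an annulus modulo sign. On these we use the Poincar\'e inequality, whose constant is $CR^2$.

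(ii) Name the ends of an edge so that $s(B)\ge s(A)$, and write
\[
(\psi_RF)(A)-(\psi_RF)(B)=\psi_R(A)(F(A)-F(B))+(\psi_R(A)-\psi_R(B))F(B).
\]
The last term is $O(|F(B)|/R)$ and vanishes unless $s(B)>s(A)$. A given $B$ belongs to at most $2d$ edges with $s(B)>s(A)$, because the moving point must be the unique extreme point of $B$ in some direction. \eop

\section{A Commutator Estimate}

Fix a smooth $\phi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let $\phi_R(A)=\phi(s(A)/R)$. Multiplication by $\phi_R$ maps $\F$ into $\F_c$. We write $[L,\phi_R]=L\phi_R-\phi_RL$.

\begin{lemma}\label{comm}
For all $F,G\in\F$,
\[
|(G,[L,\phi_R]F)|\le C\gamma_\nu(R)^{1/2}N_R(G)N_R(F).
\]
\end{lemma}

\pf {\em Step 1: a local kernel.} Put $\kappa(a,b)=\sum_{S\subset a\cap b}(-1)^{|S|}L(a\setminus S,b\setminus S)$. By M\"obius inversion, $L(A,B)=\sum_{S\subset A\cap B}\kappa(A\setminus S,B\setminus S)$. The kernel $\kappa$ is translation invariant, and it vanishes if $a$ or $b$ is empty because $L1=L^*1=0$.

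There is an integer $K\ge1$ such that $\kappa(a,b)=0$ unless $a\cup b$ has $\ell^\infty$ diameter at most $K$. Indeed, consider a term $c_{xy}\nabla_{xy}$ that involves only the sites of a box $Q$. Its contributions to $\kappa(a,b)$ all vanish if $a\triangle b\not\subset Q$, and they cancel in pairs if $a\cap b\not\subset Q$. Consequently
\begin{equation}
(G,[L,\phi_R]F)=\ssum_{(S,a,b)}\kappa(a,b)\,\big(\phi_R(S\cup b)-\phi_R(S\cup a)\big)\,G(S\cup a)F(S\cup b),
\label{triples}
\end{equation}
where $S$ is disjoint from $a\cup b$.

Since $L^*\xi(0)=\sum_z(c^*_{-z,0}-c^*_{0z})$, we have $\kappa(\{0\},b)=\chi^{-1/2}\sum_z(\hat c^*_{0z}(b+z)-\hat c^*_{0z}(b))$. Now $M_e(b-z)-M_e(b)=-e\cdot z$ and $\sum_zz\av{c^*_{0z}}_\theta=-j(\theta)$. This and the same computation for $L$ give, for $k\ge1$,
\begin{equation}
\sum_{|b|=k}\kappa(\{0\},b)M_e(b)=-\sum_{|a|=k}\kappa(a,\{0\})M_e(a)=v_k(e):=\frac{\chi^{(k-1)/2}}{k!}\,e\cdot j^{(k)}(\rho).
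\label{mom}
\end{equation}

{\em Step 2: reduction to one direction.} Only sets with spread in $[3R/4,3R]$ contribute to (\ref{triples}). By Lemma \ref{ann}(ii) it is therefore enough to prove the estimate for $F,G\in\F_c$, with $\tn\cdot$ in place of $N_R$. Let
\[
I_e(G,F)=\ssum_{(S,a,b)}\kappa(a,b)\big(M_e(S\cup b)-M_e(S\cup a)\big)G(S\cup a)F(S\cup b),
\]
and let $J_e(G,F)$ be the sum of the absolute values of these terms. With $\psi=\phi'$, Taylor's formula shows that (\ref{triples}) equals
\[
R^{-1}\sum_eI_e(\psi_RG,F)+O(R^{-2})\sum_eJ_e(G,F).
\]
We claim that
\begin{equation}
J_e(G,F)\le CR^2\tn G\,\tn F,\qquad |I_e(G,F)-v_1(e)(G,F)|\le CR\gamma_\nu(R)^{1/2}\tn G\,\tn F .
\label{claim}
\end{equation}
This implies the lemma, since $\tn{\psi_RG}\le C\tn G$ and $v_1(e)+v_1(-e)=0$.

{\em Step 3: proof of (\ref{claim}).} We repeatedly use the following fact. Let $(a,a')$ range over pairs of equal cardinality whose union has bounded diameter, and $S$ over sets disjoint from $a\cup a'$. Then
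\begin{equation}
\ssum_{(S,a,a')}(F(S\cup a)-F(S\cup a'))^2\le C\|F\|_1^2 .
\label{rearr}
\end{equation}
Indeed, there are finitely many classes $(a,a')$. For each of them a fixed product of nearest neighbour exchanges takes $S\cup a$ to $S\cup a'$, for all $S$.

Call a triple {\em active} if $\kappa(a,b)\ne0$ and $M_e(S\cup a)\ne M_e(S\cup b)$. Then $M_e(a\cup b)>M_e(S)$, so $a+Ke$ lies strictly above $S$. If $|a|=k$, the set $S\cup(a+Ke)$ has $a+Ke$ as its $k$ highest points, and it determines the triple up to boundedly many choices. By (\ref{rearr}) and Lemma \ref{hardy}(ii), with $K'$ large in terms of $K$,
\begin{equation}
\ssum_{{\rm active},\ |a|=k}G(S\cup a)^2\le
\begin{cases}CR^2\tn G^2,&k=1,\\ CR\,\tn G^2,&k\ge2.\end{cases}
\label{act}
\end{equation}
The same holds for $F(S\cup b)$. The Cauchy--Schwarz inequality now gives the bound on $J_e$. It also shows that the triples with $|a|,|b|\ge2$ contribute $O(R\tn G\,\tn F)$ to $I_e$.

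Next let $a=\{x\}$ and $|b|=k\ge1$. For an active triple with $e\cdot x\le M_e(S)+K$, the set $S\cup\{x+Ke\}$ belongs to $\C$. If $k=1$, so does $S\cup(b+Ke)$. Over these triples the sums of $G(S\cup a)^2$ and $F(S\cup b)^2$ are thus at most $CR\tn G^2$ and $CR\tn F^2$, and the contribution is again $O(R\tn G\,\tn F)$.

There remain the triples with $e\cdot x>M_e(S)+K$. For these every $b$ with $\kappa(\{x\},b)\ne0$ lies strictly above $S$, the difference of heights is $M_e(b-x)$, and $S\cup\{x\}$ determines $(S,x)$. Replace $b$ in the argument of $F$ by $b_x=\{x,x+e,\ldots,x+(k-1)e\}$. By (\ref{rearr}) the error is at most $C\|G\|\,\|F\|_1\le CR\tn G\,\tn F$. By (\ref{mom}) what is left is
\[
v_k(e)\ssum_{(S,x):\ e\cdot x>M_e(S)+K}G(S\cup\{x\})\,F(S\cup b_x).
\]
For $k=1$ this differs from $v_1(e)(G,F)$ by a sum over a part of $\C$, which is $O(R\tn G\,\tn F)$. For $2\le k<n_0$ it is zero. For $k\ge n_0$ we have $S\cup b_x\in\C_k$, so it is at most
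\[
C\|G\|\,\gamma_{d(k-1)}(R)^{1/2}\tn F\le CR\gamma_\nu(R)^{1/2}\tn G\,\tn F .
\]
The triples with $|b|=1$ and $|a|\ge2$ are treated in the same way, with the roles of $F$ and $G$ exchanged. \eop

\section{Harmonic Functions}

The purpose of this section is to prove the following Liouville theorem.

\begin{lemma}\label{liou}
If $U\in H_1$ and $LU=0$, then $U=0$ in $H_1$.
\end{lemma}

\pfof{Lemma \ref{liou} for $\nu\ge2$} Since $LU^R=0$, we have $L\phi_RU^R=[L,\phi_R]U^R$. By (\ref{coer}) and Lemmas \ref{ann}(ii) and \ref{comm}, at $R=R_i$,
\[
\|\phi_RU^R\|_1^2\le C|(\phi_RU^R,[L,\phi_R]U^R)|\le C\sqrt i\,\varepsilon_i(U).
\]
The $\varepsilon_i(U)$ are summable, so the right side tends to zero along a subsequence. The left side dominates the contribution to $\|U\|_1^2$ of the edges with spread at most $R$. \eop

It remains to treat $d=1$, which we assume until the proof of Lemma \ref{liou} is complete. Let $L_k$ be the gas in which, for each $1\le m\le k$, a hole at $x$ jumps to $x+m$ at rate one if $x+1,\ldots,x+m$ are all occupied. This is a $k$-step exclusion process \cite{G}; see also the examples in \cite{QV}. It satisfies (A1), because on a ring as many moves lead into a configuration as out of it. Its adjoint is its mirror image. Its flux $-\sum_{m\le k}m\theta^m(1-\theta)$ has degree $k+1$, so these fluxes span the polynomials that vanish at $0$ and $1$. We can therefore choose a finite sum
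\[
\hat L=\sum_k(a_kL_k+b_kL_k^*),\qquad a_k,b_k\ge0,\quad a_1,b_1>0,
\]
with the same flux as $L$. For $F=\bar f\in\F_c$ set $[F]=\av{|\sum_x\nabla_{01}\tau_xf|}$. The $L^2$ norm of the same sum is $\sqrt2\,\|F\|_1$, so $[\,\cdot\,]$ extends to a continuous norm on $H_1$.

\begin{lemma}\label{tv}
$[F]\le[F-t\hat LF]$ for all $F\in\F_c$ and $t>0$.
\end{lemma}

\pf Work on a ring of $N$ sites with at least three holes. Describe a configuration by the positions $y$ of its holes in cyclic order. Let $g_i$ be the number of particles between the holes $i$ and $i+1$, and let $y+mu_i$ be the result of moving hole $i$ by $m$. Then
\[
L_k\Phi(y)=\sum_i\sum_{m=1}^{k\wedge g_i}\big(\Phi(y+mu_i)-\Phi(y)\big).
\]
For $g_i\ge1$ put $\omega(y,i)=\Phi(y+u_i)-\Phi(y)$, and let $q(y)=\sum_lk\wedge g_l$. We have
\begin{eqnarray*}
L_k\Phi(y+u_i)-L_k\Phi(y)&=&-q(y)\omega(y,i)+\sum_{l\ne i}\sum_{m=1}^{k\wedge g_l}\omega(y+mu_l,i)
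+1_{\{g_i>k\}}\sum_{m=1}^k\omega(y+mu_i,i)\\
&&+\,1_{\{g_{i-1}<k\}}\sum_{m=0}^{g_{i-1}}\omega(y+u_i+mu_{i-1},i-1).
\end{eqnarray*}
The last sum comes from the one jump of hole $i-1$ that is allowed in $y+u_i$ but not in $y$. When $g_i\le k$, the jumps of hole $i$ add up to $-g_i\omega(y,i)$.

Thus the gradient of $L_k\Phi$ is $(B-q)\omega$, where $B$ is a matrix with nonnegative entries. We count the occurrences of a given $\omega(y',i)$, with gaps $g'$, in the three sums as the row varies.
\begin{itemize}
\item In the first sum it occurs $k\wedge g'_{l-1}$ times for each $l\ne i,i+1$. For $l=i+1$ it occurs $k\wedge(g'_i-1)=k\wedge g_i'-1_{\{g'_i\le k\}}$ times.
\item In the second it occurs once for each $m\ge1$ with $k-g'_i<m\le k\wedge g'_{i-1}$.
\item In the third it occurs once for each $m$ with $0\le m\le(k-g'_i)\wedge g'_{i-1}$.
\end{itemize}
The last two counts add up to $k\wedge g'_{i-1}+1_{\{g'_i\le k\}}$, so the total is $q(y')$. In other words, the column sums of $B$ are $q$.

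The same structure holds for $L_k^*$ by reflection, which only reverses the orientation of all the differences. It therefore holds for $\hat L$, and
\[
\sum|\omega-t(B-q)\omega|\ge\sum(1+tq)|\omega|-t\sum B|\omega|=\sum|\omega| .
\]
Apply this to $\Phi=\sum_x\tau_xf$, where $\bar f=F$. Sum over the number of holes with the Bernoulli weights, divide by $N$, and let $N\to\infty$. The configurations with fewer than three holes make an exponentially small contribution. \eop

\begin{lemma}\label{hat}
Lemma \ref{liou} holds for $\hat L$ and for $\hat L^*$.
\end{lemma}

\pf The two generators have the same form, so we treat $\hat L$. We first show that, for $F\in\F$,
\begin{equation}
\|[\hat L,\phi_R]F\|^2\le CR^{-2}\ssum_{A\in\A_R}F(A)^2,\qquad \|[\hat L,\phi_R]F\|_1\le CN_R(F).
\label{oned}
\end{equation}
In dimension one, a triple contributes to (\ref{triples}) only if $a\cup b$ lies within distance $K$ of an endpoint of $S\cup a$, and likewise of $S\cup b$. So the commutator has boundedly many nonzero entries in each row and column, each of size $O(1/R)$. This gives the first bound.

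An exchange at distance more than $2K+2$ from both endpoints of $S\cup a$ changes neither the contributing pairs $(a,b)$ nor the values of $\phi_R$. It therefore commutes with the commutator, and the corresponding edges contribute at most $CR^{-2}N_R(F)^2$ to the square of the second norm. Each set belongs to boundedly many other edges, and for these we use the first bound. This proves (\ref{oned}); the same bounds hold for $\hat L^*$.

Next, $\hat L\F_c$ is dense in $H_1$. To see this, let $Y\in H_{-1}$ vanish on it, so that $\hat L^*Y=0$. A set $A$ belongs to at most $2(s(A)+1)$ edges. Hence $\|F\|_1^2\le C\sum^*sF^2$, and by duality $\sum^*Y^2/s<\infty$. By (\ref{coer}) and (\ref{oned}),
\[
\|\phi_RY\|_1^2\le C|(\phi_RY,[\hat L^*,\phi_R]Y)|\le CR^{-1}\ssum_{A\in\A_R}Y(A)^2\longrightarrow0 .
\]
So $Y(A)$ depends only on $|A|$. Since $\sum^*_{|A|=n}1/s(A)=\infty$ for every $n\ge2$, we get $Y=0$.

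Now let $U\in H_1$ satisfy $\hat LU=0$, and put $F_i=\phi_{R_i}U^{R_i}$. As in the proof of Lemma \ref{ann}(ii), $\|U-F_i\|_1^2$ is bounded by a constant times the sum of $\varepsilon_i(U)$ and a tail of the series $\|U\|_1^2$. So $F_i\to U$ in $H_1$. By (\ref{oned}), $\hat LF_i=[\hat L,\phi_{R_i}]U^{R_i}\to0$ in $H_1$. Apply Lemma \ref{tv} to $F_i-G/t$ with $G\in\F_c$, and let $i\to\infty$ and then $t\to\infty$. The result is
\[
[U]\le[U+\hat LG].
\]
By density the right side can be made arbitrarily small. \eop

To return to $L$ we use a sector estimate of the kind found in \cite{X,V2,K}. Such estimates were used in \cite{S} to compare simple exclusion processes with the same drift.

\begin{lemma}\label{sector}
The operator $T=L-\hat L$ satisfies $|(F,TG)|\le C\|F\|_1\|G\|_1$ for $F,G\in\F_c$.
\end{lemma}

\pf The operator $T$ is the sum of the translates of $T_0=\sum_z(c_{0z}-\hat c_{0z})\nabla_{0z}$, where $\hat c_{0z}$ now denotes the rates of $\hat L$. There is a local function $v$ with $\av{T_0f}_\theta=\av{vf}_\theta$ for all $f$ and $\theta$. It has mean zero, and by (A1) its Walsh coefficients add up to zero on each translation class. Hence $v=\tau_1h-h$ for a local $h$ with $\av h=0$.

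Take $f=\sum_{|x|\le n}x\xi(x)$ with $n$ large. The two fluxes agree, so
\[
0=\av{T_0f}_\theta=\av{vf}_\theta=\theta(1-\theta)\,\partial_\theta\av h_\theta .
\]
Thus $\av h_\theta=0$ for all $\theta$. This means that $h$ has mean zero given the number of particles in an interval containing its support. Inverting the generator of symmetric exclusion on that interval, we write $h=\sum_x\nabla_{x,x+1}p$, a finite sum with $p$ local. Let $T_1=\sum_xp\,\nabla_{x,x+1}$, over the same $x$, so that $\av{T_1f}=\av{hf}$. The operator
\[
T_0'=T_0-\tau_1T_1\tau_{-1}+T_1
\]
satisfies $\av{T_0'f}=0$ for all $f$, and its translates still add up to $T$. It involves only the sites of some finite interval $I$.

Let $F=\bar f$ and $G=\bar g$. On a large ring put $\Phi=\sum_x\tau_xf$ and $\Gamma=\sum_x\tau_xg$, so that $(F,TG)=\av{\Phi\,T_0'\Gamma}$. Let $\Phi_I$ be the conditional expectation of $\Phi$ given the configuration outside $I$ and the number of particles in $I$. Then $\av{\Phi_IT_0'\Gamma}=\av{T_0'(\Phi_I\Gamma)}=0$. The $L^2$ norm of $\Phi-\Phi_I$ is at most $C\|F\|_1$ by the Poincar\'e inequality in $I$, and that of $T_0'\Gamma$ is at most $C\|G\|_1$. \eop

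\pfof{Lemma \ref{liou} for $d=1$} By Lemma \ref{sector}, $T$ is bounded from $H_1$ to $H_{-1}$. If $LU=0$, then $\hat LU=-TU\in H_{-1}$. Lemma \ref{hat} for $\hat L^*$ says that $\hat L\F_c$ is dense in $H_{-1}$, so we can choose $F_n\in\F_c$ with $\hat LF_n\to-TU$ in $H_{-1}$.

By (\ref{coer}), $\|F\|_1\le C\|\hat LF\|_{-1}$ on $\F_c$. So $F_n$ converges in $H_1$ to some $U'$, and $\hat LU'=\hat LU$. Lemma \ref{hat} gives $U'=U$. It follows that $LF_n=\hat LF_n+TF_n\to0$ in $H_{-1}$, and hence $\|F_n\|_1\le C\|LF_n\|_{-1}\to0$. \eop

\section{The Diffusion Matrix}

The dimension is again arbitrary. By (\ref{dict}), the space on which $P_t$ acts is $\{F\in\F:\|F\|<\infty\}$. Since $\F_c$ is a core, (\ref{coer}) shows that every $V$ in the domain of the generator lies in $H_1$ and satisfies
\begin{equation}
\lambda\|V\|^2+c\|V\|_1^2\le(V,(\lambda-L)V).
\label{energy}
\end{equation}

\begin{lemma}\label{solve}
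Let $U_\lambda=(\lambda-L)^{-1}\bar w_\alpha$. If $\alpha\in E$, the equation $LU=-\bar w_\alpha$ has a unique solution in $H_1$, and it is the weak limit of $U_\lambda$ as $\lambda\downarrow0$. If $\alpha\notin E$, the equation has no solution in $H_1$, and $(\bar w_\alpha,U_\lambda)\to\infty$.
\end{lemma}

\pf Suppose that $(\bar w_\alpha,U_\lambda)$ is bounded along a sequence $\lambda\downarrow0$. By (\ref{energy}), $U_\lambda$ is bounded in $H_1$ and $\lambda\|U_\lambda\|\to0$. Since $L^*\F_c\subset H_{-1}$, every weak limit point solves the equation. For $\alpha\in E$ boundedness follows from (\ref{energy}) and Lemma \ref{space}(i), and uniqueness is Lemma \ref{liou}.

It remains to exclude a solution $U$ when $\alpha\notin E$. In this case $n=n_0$ is low, $\nu=d(n-1)\in\{1,2\}$, and $(\bar w_\alpha,\one_n)\ne0$. Since $L^*\one_n=0$, for large $R$
\[
(\bar w_\alpha,\one_n)=-(\phi_R\one_n,LU^R)=(\one_n,[L,\phi_R]U^R).
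\]
We have $N_R(\one_n)^2\le CR^{\nu-2}$, so $\gamma_\nu(R)N_R(\one_n)^2\le C\log R$. Lemma \ref{comm} then gives $\varepsilon_i(U)\ge c/i$ for all large $i$, which contradicts Lemma \ref{ann}(i). \eop

\pfof{Theorem \ref{t1}} The assertion on $w_\alpha$ is in Lemma \ref{space}. The gases $L$ and $L^*$ have the same space $E$. For $\beta\in E$ let $U_\beta^*\in H_1$ solve $L^*U^*_\beta=-\bar w^*_\beta$. By Lemmas \ref{space} and \ref{solve}, the continuous functionals on $\H(\rho)$ that vanish on $L\G_\rho$ are exactly
\begin{equation}
\Lambda_\beta(g)=\beta\cdot t(g)+(\bar g,U^*_\beta),\qquad\beta\in E.
\label{ann2}
\end{equation}
They depend linearly on $\beta$, and $\Lambda_\beta(\nabla_\zeta\xi)=-\chi\,\beta\cdot\zeta$. So $\nabla_\zeta\xi\in\overline{L\G_\rho}$ exactly when $\zeta\perp E$. Moreover, for each $g\in\H(\rho)$ there is exactly one $\zeta\in E$ such that all the $\Lambda_\beta$ vanish at $g-\nabla_\zeta\xi$. \eop

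The rates in Theorem \ref{t2} rest on the next estimate. The constant $c$ in $\delta(\lambda)$ may decrease from line to line.

\begin{lemma}\label{rate}
Let $\nu\ge2$, $G\in\F_c\cap H_{-1}$ and $U=(\lambda-L)^{-1}G$. Then $\lambda\|U\|^2\le C\delta(\lambda)$ for small $\lambda$.
\end{lemma}

\pf By (\ref{energy}), $\lambda\|U\|^2+\|U\|_1^2\le C$. Let $n$ be low and $r=\lambda^{-1/2}$. There are at least $cr$ classes of $n$-point sets with spread at most $r$, so $U^2\le C\|U\|^2/r\le Cr$ on one of them. Any two of them are joined by a path of at most $Cr$ edges, so $U^2\le Cr$ on all of them.

Let $R=R_i\le\lambda^{-1/8}$ and $Z=U-U^R\in\cZ$. There are $O(R^2)$ classes of low cardinality with spread at most $2R$. For the other cardinalities we use Lemma \ref{hardy}(i), and we obtain
\begin{equation}
\lambda\ssum_{s(A)\le2R}\big(U(A)^2+Z(A)^2\big)\le CR^2\lambda^{1/2}\le C\lambda^{1/4}.
\label{inner}
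\end{equation}

Take $i\ge i_0$, with $i_0$ so large that $\phi_RG=G$. The function
\[
V=U-\phi_RU^R=(1-\phi_R)U^R+Z
\]
is in the domain of the generator, and $(\lambda-L)V=\lambda\phi_RZ+[L,\phi_R]U^R$. Since $L^*Z=0$ and $(Z,G)=0$,
\[
(Z,[L,\phi_R]U^R)=-(\phi_RZ,LU)=-\lambda(\phi_RZ,U).
\]
Therefore
\[
(V,(\lambda-L)V)=((1-\phi_R)U^R,[L,\phi_R]U^R)-\lambda(\phi_RZ,\phi_RU^R).
\]

Put $t_i=\sum_{l\ge i}\varepsilon_l(U)$. As $V=U$ on $\A_{R_l}$ for $l>i$, Lemma \ref{ann}(i) gives $t_{i+1}\le C\|V\|_1^2$. Let $i_1$ be the largest $i$ with $R_i\le\lambda^{-1/8}$. Combining (\ref{energy}), Lemma \ref{comm} and (\ref{inner}), we get for $i_0\le i\le i_1$
\begin{equation}
\lambda\|V\|^2+t_{i+1}\le Q\,(t_i-t_{i+1})+\eta,\qquad Q=C\gamma_\nu(R_{i_1})^{1/2},\quad\eta=C\lambda^{1/4}.
\label{hole}
\end{equation}
Hence $t_{i+1}-\eta\le\frac{Q}{1+Q}(t_i-\eta)$, and $t_{i_1}\le\eta+Ce^{-c(i_1-i_0)/Q}$. Here $i_1\asymp\log(1/\lambda)$, while $Q\le C$ if $\nu\ge3$ and $Q\le C\sqrt{i_1}$ if $\nu=2$. So $Qt_{i_1}\le C\delta(\lambda)$.

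Now (\ref{hole}) with $i=i_1$ bounds $\lambda\|V\|^2$. We have $V=U$ on the sets with spread above $2R$, and (\ref{inner}) covers the remaining sets. \eop

\pfof{Theorem \ref{t2}} Consider $U_\lambda=(\lambda-L)^{-1}G$ and $Y_\lambda=(\lambda-L^*)^{-1}F$, where $G=\bar w_\alpha$ and $F=\bar w^*_\beta$. Then
\[
\frac{d}{d\lambda}(F,U_\lambda)=-(Y_\lambda,U_\lambda).
\]
Let $\nu\ge2$ and $\alpha\in E$; the case $\beta\in E$ is the same with $L$ and $L^*$ exchanged. If $\beta\in E$ too, then $\lambda\|Y_\lambda\|^2\le C$. Otherwise, for $\alpha\ne0$, we must have $d=\nu=2$. Then $F$ differs from an element of $\F_c\cap H_{-1}$ by a multiple of the indicator of the class of $\{0,e_1\}$. Lemma \ref{hardy}(ii) with $k=2$ and $R=\lambda^{-1/2}$, together with (\ref{energy}), gives
\[
(F,Y_\lambda)^2\le C\log(1/\lambda)\,(F,Y_\lambda),\qquad\text{so}\qquad\lambda\|Y_\lambda\|^2\le C\log(1/\lambda).
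\]
In both cases Lemma \ref{rate} yields
\begin{equation}
\lambda\|Y_\lambda\|\,\|U_\lambda\|\le C\delta(\lambda).
\label{prod}
\end{equation}
The derivative is thus at most $C\delta(\lambda)/\lambda$ in absolute value. Integration gives the limit and the rate.

If $\alpha,\beta\in E$, then $(F,U_\lambda)=(\bar w_\alpha,Y_\lambda)\to(\bar w_\alpha,U^*_\beta)$ by Lemma \ref{solve}. By (\ref{gk}) and (\ref{ann2}), $\chi\,\alpha\cdot D_\lambda\beta\to-\Lambda_\beta(w_\alpha)$. Applying $\Lambda_\beta$ to (\ref{D}) shows that this limit is $\chi\,\alpha\cdot D\beta$.

If $\alpha\notin E$, then $q_\lambda=(\bar w_\alpha,U_\lambda)\to\infty$ by Lemma \ref{solve}. Since $j^*=-j$, we have $\bar w_\alpha+\bar w^*_\alpha\in H_{-1}$. So (\ref{energy}) gives $-(\bar w^*_\alpha,U_\lambda)\ge q_\lambda-C\sqrt{q_\lambda}\to\infty$. The convergence of $D_\lambda-D_\lambda^T$ follows because $E$ has codimension at most one. \eop

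\noindent{\bf Remark.} The convergence and its rate hold for $(F,(\lambda-L)^{-1}G)$ with any $F,G\in\F_c\cap H_{-1}$, by the same proof. They also hold in real time. Take $\lambda=1/t$ and $I(s)=\int_0^sP^*_rF\,dr$. Writing $F=(\lambda-L^*)Y_\lambda$ gives $\|I(s)\|\le3\|Y_\lambda\|$ for $s\le t$. Writing $G=(\lambda-L)U_\lambda$ gives
\[
\frac1t\int_0^t\!\!\int_0^s(F,P_rG)\,dr\,ds-(F,U_\lambda)=\frac\lambda t\int_0^t(I(s),U_\lambda)\,ds-\frac1t(I(t),U_\lambda),
\]
which is $O(\delta(1/t))$ by (\ref{prod}).
\medskip

\pfof{Theorem \ref{t3}} The resolvent term in (\ref{gk}) is unchanged when we exchange $L$ with $L^*$ and $\alpha$ with $\beta$. To prove $D_\lambda^*=D_\lambda^T$ we therefore need $\sigma^*(\beta,\alpha)=\sigma(\alpha,\beta)$. The change of variables $\xi\mapsto\xi^{0z}$ in the terms of $W^*$ gives
\[
\sigma(\alpha,\beta)+\sigma^*(\alpha,\beta)=\sum_z(\alpha\cdot z)(\beta\cdot z)\av{c_{0z}},
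\]
so the antisymmetric parts of $\sigma$ and $\sigma^*$ are opposite. Next let $C_z(x)=\av{c_{0z}(\xi(x)-\rho)}$. From $L\xi(0)=\sum_z(c_{-z,0}-c_{0z})$ we obtain
\[
\sum_x(\alpha\cdot x)^2\av{(\xi(x)-\rho)L\xi(0)}=-\sum_{x,z}(\alpha\cdot z)\big(\alpha\cdot(2x-z)\big)C_z(x)=2\sigma(\alpha,\alpha).
\]
By translation invariance, replacing $L$ by $L^*$ on the left amounts to replacing $x$ by $-x$. So the symmetric parts of $\sigma$ and $\sigma^*$ agree, and $D^*_\lambda=D_\lambda^T$. Theorem \ref{t2} then gives $D^*=D^T$.

For symmetry it now suffices to show that $D^*_\lambda=D_\lambda$, which is clear for a reversible gas. In the other case we use the reflection argument of \cite{Lo}. Let $\Theta f(\xi)=f(\xi(-\,\cdot))$. The hypothesis on the $r_z$ says that $c^*_{xy}=\Theta c_{-x,-y}$. Hence $L^*=\Theta L\Theta$ and $w^*=-\Theta w$. The map $\Theta$ preserves $\av{\cdot,\cdot}_0$ and changes the sign of $t$. So both terms in (\ref{gk}) are the same for $L$ and $L^*$. \qquad$\Box$

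\end{document}
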